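# The Local-Global Principle for Circle Packings with Cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every admissible integer is a bend in an orbit of an integral Kleinian circle packing, provided that the circles of the orbit have tangencies or the symmetry group has a cusp of rank two. No congruence subgroup is assumed. In particular, the asymptotic local-global principle holds for all integral polyhedral packings, and for all superintegral packings without tangencies.

&nbsp;

Which integers are bends in an integral circle packing? For the Apollonian gasket, almost all of those which pass the congruence tests are [BK]. The proof rests on a piece of good fortune: the circles touch, and the stabilizer of each is a *congruence* group. Kontorovich and Nakamura [KN] end their paper by showing that this hypothesis fails for infinitely many crystallographic packings, and they leave the problem open for those. Is the congruence condition needed? Must the circles touch at all? We show that the answer to both questions is no:

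- **(I)** a cusp of rank two is enough, even if all the circles are disjoint, and
- **(II)** a tangency is enough, whatever the stabilizers may be.

**Definition 1.** A circle packing $\mathscr P$ is *Kleinian* [KK] if its limit set is that of a geometrically finite group $\Gamma<\mathrm{Isom}(\mathbb H^3)$, called a *symmetry group*. It is *crystallographic* if $\Gamma$ can be taken to be a reflection group. It is *integral* if all bends (signed reciprocal radii) are integers, and *superintegral* if they remain so under the group generated by inversions in its circles.

The open discs of $\mathscr P$ are the components of the domain of discontinuity of $\Gamma$. By Ahlfors' finiteness theorem they form finitely many orbits, and the stabilizer of each is a Fuchsian lattice.

**Definition 2.** An integer is *admissible* for $\mathscr B\subset\mathbb Z$ if it lies in $\mathscr B+q\mathbb Z$ for every $q\ge1$. The set $\mathscr B$ satisfies the *asymptotic local-global principle* if the positive admissible integers outside $\mathscr B$ have density zero. A set of circles satisfies the principle if its set of bends does.

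The principle passes to finite unions. Here is our main result.

**Theorem 3.** *Let $\mathscr P$ be an integral Kleinian circle packing with symmetry group $\Gamma$, and let $\mathcal C\in\mathscr P$. Assume that either*

- *(I) $\Gamma$ has a cusp of rank two, or*
- *(II) $\mathcal C$ is tangent to another circle of $\mathscr P$.*

*Then the orbit $\Gamma\cdot\mathcal C$ satisfies the asymptotic local-global principle. Its admissible integers form a nonempty finite union of arithmetic progressions.*

**Corollary 4.** *The principle holds for every integral polyhedral packing. It holds for every superintegral Kleinian circle packing which has no tangencies, or whose circles form a single orbit. The bends of every superintegral Kleinian circle packing have positive lower density.*

Indeed, every circle of a polyhedral packing has a tangency. The supergroup of a superintegral packing is non-uniform [KK, Classification Theorem], so $\Gamma$ is not convex cocompact and has a cusp. A cusp of rank one is a point where two of the discs touch. Hence (I) or (II) applies to at least one orbit, and the corollary follows.

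The subject began with Sarnak's observation [Sar] that the bends around a fixed Apollonian circle are the primitive values of a shifted binary form. From it came positive density [BF1], density one [BK], and the octahedral case [Zha]. The closest earlier result is that of Fuchs, Stange and Zhang [FSZ]. They prove the principle, with a power saving, when $\mathcal C$ is tangent to a circle with congruence stabilizer, and they ask for a method that works without this condition. Recent density-one results such as [RS] still go through their theorem. The exceptional set can be infinite [HKRS].

We prove Theorem 3 in the following form. Let $K$ be an imaginary quadratic field with ring of integers $\mathcal O$, discriminant $d_K$ and norm $N$.

**Theorem 5.** *Let $\Gamma<\mathrm{SL}_2(\mathcal O)$ be Zariski dense in the real group $\mathrm{SL}_2(\mathbb C)$. Let $H$ be an indefinite binary Hermitian form over $K$ which is nonnegative on the limit set of $\Gamma$, and let $0\ne u\in K^2$ satisfy $H(\Gamma u)\subset\mathbb Z$. Assume that either*

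- *(I) $\Gamma$ contains a unipotent subgroup of rank two, or*
- *(II) the circle $H=0$ is tangent to the circle of another such form $H'$, and the stabilizers of $H$ and $H'$ in $\Gamma$ are lattices in $\mathrm{SU}(H)$ and $\mathrm{SU}(H')$.*

*Then $H(\Gamma u)$ satisfies the asymptotic local-global principle.*

To deduce Theorem 3, we recall the subarithmeticity argument of [KN, KK]. Represent an oriented circle by the Hermitian form of determinant $-1$ which is negative on its disc. The bend is the value of the form at $(1,0)$. The symmetry group is Zariski dense, so the translates of the bend functional span the dual of the space of forms. They are integral on the $\mathbb Z$-span of $\Gamma\cdot\mathcal C$, which is therefore an invariant lattice.

The determinant is the only invariant quadratic form up to scaling, so a multiple of it is rational on this lattice. The bend functional is rational and isotropic. Hence the rational space is similar to the space of Hermitian forms over some $K$. After conjugation, a subgroup of finite index in $\Gamma$ lifts to $\mathrm{SL}_2(\mathcal O)$, and the bends form finitely many sets $H(\Gamma u)$. In case (II) the form of the second circle is rational up to scaling, since it spans the only line fixed by its stabilizer. So Theorem 5 applies.

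&nbsp;

**§ Shifted Norm Forms**

We are free to change the $K$-basis, to pass to a subgroup of finite index, and to multiply $u$ and $H$ by positive integers. We use this to arrange that $u\in\mathcal O^2$ and
$$H(y)=k\,N(\ell(y))+\kappa\,c(y),\qquad k,\kappa\in\mathbb Z,\quad k>0,\quad \kappa\ne0,$$
with $\ell$ and $c$ as follows.

In case (I), take basis vectors fixed by two conjugates of the unipotent group, the first vector lying off the circle $H=0$. Then $\Gamma$ contains $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ for all $t\in M\mathcal O$, for some integer $M$. After rescaling the basis,
$$\ell(y)=y_1+\beta y_2\quad(\beta\in\mathcal O),\qquad c(y)=N(y_2).$$

In case (II), the point of tangency is $K$-rational. Move it to $y_1=0$ and make $H'$ a multiple of $c$, where
$$\ell(y)=y_1,\qquad c(y)=(y_1\bar y_2-\bar y_1y_2)/\sqrt{d_K}.$$
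Then $\Gamma\cap\mathrm{SL}_2(\mathbb Z)$ has finite index in $\mathrm{SL}_2(\mathbb Z)$, and $|c(y)|$ is the index of $\mathcal L_y=\mathbb Zy_1+\mathbb Zy_2$ in $\mathcal O$. After rescaling the basis, $H(y)=\kappa\,c(Dy)$ with $D=\left(\begin{smallmatrix}1&0\\\theta&1\end{smallmatrix}\right)$ and $\theta\in\mathcal O$. An integer $M$, depending only on $\Gamma$ and $H$, will be chosen for this case in §(II).

Let $w$ exceed all primes dividing $2d_Kk\kappa M\,N(u_1\mathcal O+u_2\mathcal O)$. Put $\mathbb Z_w=\prod_{p\le w}\mathbb Z_p$, and let $\overline\Gamma_w$ be the closure of $\Gamma$ in $\mathrm{SL}_2(\mathcal O\otimes\mathbb Z_w)$. Call $y_0\in\overline\Gamma_wu$ *generic* if $N(\ell(y_0))\,c(y_0)H(y_0)\in\mathbb Z_w$ has no zero component.

**Proposition 6.** *Let $w$ be large, let $y_0$ be generic, and let $W=(\prod_{p\le w}p)^j$ with $j$ large in terms of $w$ and $y_0$. Among the positive integers $n\equiv H(y_0)\pmod W$, those outside $H(\Gamma u)$ have relative upper density at most $Cw^{-1/2}$, where $C$ depends only on $\Gamma,H,u$.*

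This implies Theorem 5. By strong approximation [Wei], the closure of $\Gamma$ in $\mathrm{SL}_2(\widehat{\mathcal O})$ is open. The form $H$ is a submersion away from $0$, and it maps $\mathrm{SL}_2(\mathcal O_p)u$ onto $\mathbb Z_p$ for large $p$. So the admissible integers form a finite union of progressions, and $H(\overline\Gamma_wu)$ is compact and open.

If $a\in H(\overline\Gamma_wu)$ has no zero component, its fiber is locally a product of open subsets of irreducible quadrics, none contained in the cone $N(\ell)c=0$. The fiber therefore contains a generic point. Thus, as $j\to\infty$, Proposition 6 applies to a proportion tending to one of the admissible classes mod $W$. The exceptional set has upper density at most $Cw^{-1/2}$, and we let $w\to\infty$.

*From now on $w,y_0,j$ are fixed. The letters $C,\eta$ denote positive constants independent of them, while $\ll$, $O$ and $o$ may depend on them.*

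Put $a=H(y_0)$ and $\alpha_0=\ell(y_0)$. Choose $\mathcal U=\prod_{p\le w}(1+p^{i_p}\mathcal O_p)$ so that $kN(\alpha_0\,\mathcal U)=kN(\alpha_0)+W\mathbb Z_w$. The exponents $i_p$ grow with $j$. Let $W'$ be a sufficiently high power of $W$, and replace $y_0$ by a vector of $\Gamma u$ congruent to it mod $W'$. Let $\Gamma_1=\{\gamma\in\Gamma:\gamma\equiv1\bmod W'\}$ and $\mathcal Y=\Gamma_1y_0$.

For $y\in\mathcal Y$, let $A_y$ be the set of $\alpha\in\mathcal O$ which lie in $\alpha_0\,\mathcal U$ and, for all $p>w$, satisfy
$$\alpha\in y_1+y_2\mathcal O_p\quad\text{(case I)},\qquad\qquad \alpha\in\mathcal L_y\otimes\mathbb Z_p\quad\text{(case II)}.$$
This is a coset of a lattice, of density $d_y\asymp1/|c(y)|$ in $\mathcal O$. The numbers $kN(\alpha)+\kappa c(y)$, $\alpha\in A_y$, are all congruent to $a$ mod $W$.

- In case (I), $\alpha=\ell(y)+ty_2$ with $t\in M\mathcal O$, so all these numbers lie in $H(\Gamma u)$.
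- In case (II), $\alpha=vy=v_1y_1+v_2y_2$ for an integer row $v\equiv(1,0)\bmod M\prod_{p\le w}p$. The number lies in $H(\Gamma u)$ if $v$ is the first row of an element of $\Gamma\cap \mathrm{SL}_2(\mathbb Z)$.

Fix a smooth $\psi\ge0$, supported in $[\frac12,3]$ and at least $1$ on $[1,2]$. With $\nu=2\pi/\sqrt{|d_K|}$, set
$$\langle f\rangle=\frac W{X\int\psi}\sum_{n\equiv a\,(W)}f(n)\,\psi\Big(\frac nX\Big),\qquad R_y(n)=\frac k{\nu Wd_y}\,\#\{\alpha\in A_y:kN(\alpha)+\kappa c(y)=n\}.$$
Proposition 6 will follow once we show that
$$\langle\mathbf 1_{n\notin H(\Gamma u)}\rangle\le Cw^{-1/2}+o(1)\qquad(X\to\infty).\tag{1}$$
We shall average $R_y$ over a random $y$. This needs four lemmas, which use standard methods; compare [DRS, BR].

Write $G=\mathrm{SL}_2(\mathbb R)$, and let $\Delta(q)$ be the principal congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$. Let $\sigma$ be a unitary representation, with finite image, of a subgroup $\Delta'<\mathrm{SL}_2(\mathbb Z)$ of finite index. Denote by $\lambda_{\Delta'}(\sigma)$ the infimum of $\int|\nabla f|^2/\int|f|^2$ over functions on $\mathbb H^2$ with $f(\gamma z)=\sigma(\gamma)f(z)$, the integrals being over $\Delta'\backslash\mathbb H^2$.

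**Lemma 7.** *Let $F:G\to\mathbb C$ be bounded by $1$ and supported in $\|g\|\le Y$. Suppose that $|F(g_1gg_2)-F(g)|\le A(\|g_1-1\|+\|g_2-1\|)$ for $g_i$ near $1$, with $A\ge1$. If $\lambda_{\Delta'}(\sigma)\ge\lambda>0$, then for every $h_0\in\mathrm{SL}_2(\mathbb Z)$,*
$$\Big\|\sum_{\gamma\in\Delta'}F(h_0\gamma)\sigma(\gamma)\Big\|\le C_\lambda AY^{2-\eta_\lambda},$$
*where $C_\lambda,\eta_\lambda>0$ depend only on $\lambda$. If $\Delta'$ is a congruence subgroup, the same bound holds for $\sum F(h_0\gamma)-\int F/\mathrm{vol}(\Delta'\backslash G)$, with absolute constants.*

*Proof.* Let $\pi$ be the representation of $G$ induced from $\sigma$. Its spherical spectrum is at least $\lambda$. By the classification of the unitary dual and [CHH], its matrix coefficients are bounded by $\|g\|^{-\eta'}$ times Sobolev norms, with $\eta'=\eta'(\lambda)>0$. Let $f,f'$ be bumps of width $\epsilon$ and mass one at $1$ and $h_0^{-1}$, multiplied by unit vectors. Their Sobolev norms are at most $\epsilon^{-C}$, independently of $\Delta'$ and $h_0$.

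Unfolding $\int F(g)\langle\pi(g)f,f'\rangle\,dg$ gives a matrix entry of our sum, with $F$ smoothed on both sides at scale $\epsilon$. There are $O(Y^2)$ elements of $\mathrm{SL}_2(\mathbb Z)$ of norm $O(Y)$. So the sum is $O(A\epsilon Y^2+\epsilon^{-C}Y^{2-\eta'})$, and we take $\epsilon$ to be a small negative power of $Y$. For the last claim, argue on the complement of the constants and use Selberg's bound $\lambda_1\ge3/16$. ∎

The lemma also handles sums over primitive rows $v\equiv(1,0)\bmod M$ with a weight $\Psi(v)$. Sum instead over $h\in\Delta(M)$, with rows $h_1,h_2$, using $F(h)=\Psi(h_1)\,\phi(h_1\cdot h_2/|h_1|^2)$. Here $\phi$ is a bump whose $M\mathbb Z$-translates add up to $1$. If $\Psi$ is a bump function of $N(vy)/X$, with $|y|\le T$ and $c(y)\ne0$ as in case (II), we can take $A=T^C$ and $Y=T^C\sqrt X$.

**Lemma 8.** *Let $A,A'\subset\mathcal O$ be cosets of lattices of index at most $T$, with densities $d,d'$, and let $0<|b|\le T$. For fixed $\Psi\in C_c^\infty(0,\infty)$,*
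$$\sum_{\substack{\alpha\in A,\ \alpha'\in A'\\N\alpha-N\alpha'=b}}\Psi\Big(\frac{N\alpha}X\Big)=dd'\nu^2X\int\Psi\cdot\prod_p\int_{\mathbb Z_p}f_p(m)f'_p(m-b)\,dm+O(T^CX^{1-\eta}).$$
*Here $f_p,f'_p$ are the probability densities of the norm on the closures of $A,A'$ in $\mathcal O_p$.*

*Proof.* The matrices $\left(\begin{smallmatrix}\alpha&\alpha'\\\bar\alpha'&\bar\alpha\end{smallmatrix}\right)$ form a split quaternion algebra. Identify it with $M_2(\mathbb Q)$ so that $\mathcal O^2\subset M_2(\mathbb Z)$. Our equation becomes $\det x=b$, with congruence conditions to a modulus $q\le CT^2$. Its solutions form at most $T^C$ cosets $x\Delta(q)$, with $\|x\|\le T^C$. Apply Lemma 7 to each.

By strong approximation, these cosets correspond bijectively to the orbits of $\overline{\Delta(q)}$ on the solutions in $M_2(\widehat{\mathbb Z})$. The Tamagawa number of $\mathrm{SL}_2$ is one, so $\mathrm{vol}(\Delta(q)\backslash G)\,\mathrm{vol}(\overline{\Delta(q)})=1$. The main terms therefore add up to the product of the real and $p$-adic densities of $\det x=b$, which is the stated expression. ∎

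Let $f_{y,p}$ be the probability density of $kN(\alpha)+\kappa c(y)$ on the closure of $A_y$ in $\mathcal O_p$, and put $s_p=\int f_{y,p}f_{y',p}$. For $p\le w$ this density is uniform on $a+W\mathbb Z_p$. Hence, if $|y|,|y'|\le T$ and $c(y)\ne c(y')$,
$$\langle R_y\rangle=1+O(T^CX^{-\eta}),\qquad\langle R_yR_{y'}\rangle=\prod_{p>w}s_p+O(T^CX^{-\eta}).\tag{2}$$
We abbreviate $c=c(y)$ and $c'=c(y')$.

**Lemma 9.** *Let $p>w$, $p^r\,\|\,c$ and $p^{r'}\|\,c'$.*

1. *If $r=r'=0$, then $s_p\le1+1/p$, and $s_p\le1$ unless $p\mid c-c'$.*
2. *In case (I), if $r>0$ and $p\nmid y_2$, then $s_p=1$.*
3. *In case (II), $s_p\le1+\sqrt{(2r+1)(2r'+1)}$. If $r'=0$, then $s_p\le1+\sqrt{(2r+1)/p}$.*

*Proof.* If $r=0$, the Fourier coefficient of $f_{y,p}$ at a reduced fraction $b/p^i$ is the Gauss sum $(\frac{d_K}p)^ip^{-i}e(b\kappa c/p^i)$. Parseval gives (1), as well as $\|f_{y,p}-1\|_2^2=1/p$.

In (2), the prime $p$ splits. One coordinate of $\alpha\in\mathbb Z_p\times\mathbb Z_p$ is a unit and the other is free, so $f_{y,p}=1$.

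In (3), $y_1$ and $y_2$ generate $\mathcal O_p$, so $\mathcal L_y\otimes\mathbb Z_p$ contains a unit. It is then a unit multiple of the order $\mathbb Z_p+p^r\mathcal O_p$, on which the norm is equivalent to $x_1^2-d_Kp^{2r}x_2^2$. The Fourier coefficient at $b/p^i$ has squared modulus $p^{-i-\max(0,i-2r)}$. Thus $\|f_{y,p}-1\|_2^2\le2r+1$, and we apply Cauchy–Schwarz. ∎

**Lemma 10.** *There is $\eta_0>0$, depending only on $\Gamma$, with the following property. For any nonzero Hermitian form $f$ and all large $T_1$, at least $T_1^{1+\eta_0}$ vectors $y\in\mathcal Y$ have $|y|^2\le T_1$ and $|f(y)|\gg|y|^2$.*

*Proof.* The group $\Gamma$ contains a subgroup of divergence type, with critical exponent $1$ and smaller limit set. So its critical exponent $\delta$ exceeds $1$ [DOP]. By [Rob], $\Gamma_1$ has $T_1^{\delta+o(1)}$ elements with $\|\gamma\|^2\le T_1$.

By Zariski density and compactness, we can multiply each $\gamma$ on the right and on the left by elements of a fixed finite subset of $\Gamma_1$ so that $y=\gamma y_0$ has $|y|\gg\|\gamma\|$ and $|f(y)|\gg|y|^2$. Two such matrices with the same $y$ differ by $y$ times a row vector that kills $y_0$, and this row vector is bounded. So each $y$ arises $O(1)$ times. ∎

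&nbsp;

**§(I): Cusps of Rank Two**

We prove (1) in case (I). Let $T=T_1^7$, and let $X$ be a large fixed power of $T$. Choose $y''$ uniformly from the vectors of Lemma 10 with $f=c$, so that $|y_1''|\ll|y_2''|$. Choose $t,t'\in W'\mathcal O$ uniformly with $T_1\le|t|\le2T_1$ and $T_1^2\le|t'|\le2T_1^2$. Put
$$y_1=y_1''+ty_2'',\qquad y_2=y_2''+t'y_1.$$
Then $y\in\mathcal Y$, $|y|^2\ll T$ and $|y_2''|\ll|y_1|\ll|y_2|$.

The set $A_y$ determines $y_2$, and $y_1$ mod $y_2$, up to $O(1)$ choices. Division with remainder then recovers $y$, $t'$, $t$ and $y''$ up to $O(1)$ choices. So for every set $A$,
$$\mathbf P(A_y=A)\ll T^{-1-\eta_0/7}.\tag{3}$$

Call $y$ *good* if no rational prime $p>w$ divides $y_1$ or $y_2$. The condition $p\mid y_1$ confines $t$ to at most one class mod $p$. It has probability at most $Cp^{-2}+O(T_1^{-2})$, and only $p\ll T_1^{3/2}$ can occur. For $y_2$ the corresponding bounds are $Cp^{-2}+O(T_1^{-4})$ and $p\ll T_1^{7/2}$. Hence $y$ is good with probability at least $1-C/w-o(1)$.

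Set $R=\mathbf E[\mathbf 1_{\rm good}R_y]$. By (2), $\langle R\rangle\ge1-C/w-o(1)$. We bound $\langle R^2\rangle$ using an independent copy $y'$.

First take $c\ne c'$. Suppose $p\nmid y_1$. As $t'$ varies mod $p$, either $y_2$ is uniform in $\mathcal O/p$, or it is a fixed unit at one prime above $p$ and uniform at the other. So $c$ takes any given value mod $p$ with probability at most $2/p$. By (2), Lemma 9 and the Chinese remainder theorem, these pairs contribute at most
$$o(1)+\mathbf E\Big[\mathbf 1_{\text{both good},\,c\neq c'}\sum_{d\mid c-c'}\frac1d\Big]\le\sum_{d\le T_1}\frac{2^{\omega(d)}}{d^2}+o(1)\le1+\frac Cw+o(1).$$
Here $d$ runs over squarefree products of primes $>w$. The terms $d>T_1$ are negligible by the divisor bound.

Now take $c=c'$. Given $c$ and $n\asymp X$, there are $X^{o(1)}$ elements $\alpha$ with $kN(\alpha)+\kappa c=n$. Each lies in $T^{o(1)}$ sets $A_y$ with $c(y)=c$, since $\alpha$ and the ideal $(y_2)$ determine $A_y$. By (3),
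$$\mathbf E[\mathbf 1_{c(y)=c}R_y(n)]\ll X^{o(1)}T^{-\eta_0/7}.$$
These pairs therefore contribute $o(1)$.

Altogether $\langle(R-1)^2\rangle\le C/w+o(1)$. Every $n$ with $R(n)>0$ lies in $H(\Gamma u)$, so (1) follows. This proves case (I).

&nbsp;

**§(II): Tangencies**

The new difficulty is that congruences cannot tell whether $v$ is the first row of an element of $\Gamma$. We record the obstruction as a color.

Let $\Gamma'$ be the normal core of $\Gamma\cap\mathrm{SL}_2(\mathbb Z)$ in $\mathrm{SL}_2(\mathbb Z)$. Choose $M\ge3$, divisible by the index of $\Gamma'$, so that $\Delta(M)\Gamma'$ is as small as possible. Put $\Delta=\Delta(M)$ and $\mathfrak G=\Delta/(\Delta\cap\Gamma')$. Then *every congruence subgroup of $\Delta$ maps onto $\mathfrak G$*.

The *color* of a primitive row $v\equiv(1,0)\bmod M$ is the image in $\mathfrak G$ of any $h\in\Delta$ with first row $v$. It is well defined because the lower unipotent elements of $\Delta$ lie in $\Gamma'$. If $v$ has trivial color, then $kN(vy)+\kappa c(y)\in H(\Gamma u)$.

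The group $D\,\mathrm{Stab}_\Gamma(H)D^{-1}$ also has finite index in $\mathrm{SL}_2(\mathbb Z)$. It defines a second coloring, and we choose $M$ to serve for both.

Our plan is to replace some of the prime factors of $\alpha$ by their conjugates. This preserves $N(\alpha)$ but moves $v$ along a Hecke correspondence, and we show that it scrambles the color. A typical $\alpha$ of norm $X$ has about $(\log X)^{\log2}$ such variants. Conjugating prime factors is an old device [EH], and the same threshold governs representation by binary forms in [BF2, GS]. We shall use slightly more than $(\log X)^{\log 2}$ shifts $c$, so that almost all integers are covered. Since $\delta>1$, each shift carries enough lattices $\mathcal L_y$ for many variants to land in one of them.

For a representation $\sigma$ of a congruence subgroup, with finite image, let $\lambda(\sigma)$ be the infimum of $\lambda_{\Delta'}(\sigma)$ over all smaller congruence subgroups $\Delta'$. For $g\in\mathrm{SL}_2(\mathbb Q)$, put $\sigma^g(\gamma)=\sigma(g^{-1}\gamma g)$. This is again defined on a congruence subgroup, and $\lambda(\sigma^g)=\lambda(\sigma)$. The scrambling comes from the following theorem, which we prove in the next section.

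**Theorem 11.** *Let $\rho$ be a nontrivial irreducible representation of $\mathfrak G$. Then $\lambda(\rho)>0$. For each prime $p\nmid M$ there is $\lambda_p>0$ such that*
$$\lambda(\rho\otimes\bar\rho^{\,g})\ge\lambda_p$$
*for every $g\in\mathrm{SL}_2(\mathbb Q)$ whose denominator is divisible by $p$ but not by $p^2$.*

The point is that the rest of the denominator is arbitrary. We also need shifts which are evenly spread, and these come from the stabilizer of $H$.

**Lemma 12.** *There are $\vartheta,\eta_1\in(0,\frac12)$, independent of $w,y_0,j$, such that for all large $T$ there is a random $y\in\mathcal Y$ with $|y|^2\ll T$ and the following properties.*

1. *$\mathbf P(A_y=A)\ll T^{-1-\eta_1}$ for every $A$.*
2. *$\mathbf P(c=c')\le T^{-1+o(1)}$, where $y'$ is an independent copy.*
3. *If $d\le T^\vartheta$ is a squarefree product of primes $>w$, then $\mathbf P(c\equiv b\bmod d)\le C^{\omega(d)+1}/d$ for all $b$. Also $\mathbf P(p^2\mid c)\le C/p^2$ for $w<p\le T^\vartheta$.*

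*Proof.* Put $T_1=T^\vartheta$ with $\vartheta$ small, and take the vectors $y''$ of Lemma 10 with $f=H$. The entries of $Dy''$ form a basis of a lattice of index $|H(y'')/\kappa|\gg|y''|^2$. A lattice has $O(1)$ bases which are this close to reduced. So we may keep $\gg T_1^{1+\eta_0}$ vectors $y''$ with distinct lattices.

For each of them, consider the elements $\alpha=vDy''$ with $v\equiv(1,0)\bmod W'$. They form a lattice coset of index $\ll T_1$. Let $B^+$ consist of those with $T\le N\alpha\le2T$ which are units at the primes $p>w$ dividing $H(y'')$. It fills a proportion $T^{-o(1)}$ of the coset in this annulus. At least half of its elements have $v$ primitive.

Let $B\subset B^+$ consist of the elements with $v$ primitive and trivial in the second coloring. By Lemma 7 and the first claim of Theorem 11, the colors equidistribute in each relevant congruence class, with total error $O(T_1^CT^{1-\eta})$. Hence $|B|\ge|B^+|/C$.

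Choose $y''$ uniformly, and then $\alpha\in B$ uniformly. Complete $v$ to $h\in\Delta(W')$, and set $y=D^{-1}hDy''\in\mathcal Y$. We can choose the second row of $h$ so that $|y|\ll|\alpha|$. Then
$$y_1=\alpha,\qquad H(y)=H(y''),\qquad c(y)=\frac{H(y'')-kN(\alpha)}\kappa,$$
so that $|c(y)|\asymp T\gg|y|^2$. Each pair $(y'',\alpha)$ has probability at most $T^{-1-\vartheta\eta_0+o(1)}$.

The set $A_y$ determines $\mathcal L_y$, which has $O(1)$ bases with $|y|^2\ll|c(y)|$. In turn $y$ determines $\alpha$ and the lattice of $Dy''$. This gives (1) with $\eta_1=\vartheta\eta_0/2$.

For (2), first fix two base vectors with different values of $H$. Apply Lemma 8 to their cosets. By the estimates of Lemma 9 and the divisor bound, the product of local factors is $T^{o(1)}$. So $c=c'$ has conditional probability at most $T^{-1+o(1)}$.

If instead the values of $H$ agree, then $c=c'$ forces $N\alpha'=N\alpha$, which leaves $T^{o(1)}$ choices of $\alpha'$. Each choice determines the second lattice, which equals $\alpha'(\mathbb Z_p+H(y'')\mathcal O_p)$ at the primes $p>w$ dividing its index and is fixed at $p\le w$. So this case contributes $O(T^{-1})$.

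For (3), at the cost of a factor $C$ we may fix $y''$ and take $\alpha$ uniform in $B^+$. If $p\nmid H(y'')$, then $\alpha$ is equidistributed in $\mathcal O_p$, and both local bounds follow by counting norms. If $p\mid H(y'')$, then $N\alpha$ is equidistributed over a nonzero square class mod $p$, and $p\nmid c$. The Chinese remainder theorem finishes the proof. ∎

Call $y$ *good* if $\sum_{p\mid c,\,p>w}1/p\le1$ and $p^2\nmid c$ for all $w<p\le T^\vartheta$. By Lemma 12(3), this sum has mean at most $C/w+o(1)$, and $y$ is good with probability at least $1-C/w-o(1)$. We claim that
$$\mathbf E\Big[\mathbf 1_{\text{both good},\ c\ne c'}\prod_{p>w}s_p\Big]\le1+Cw^{-1/2}+o(1).\tag{4}$$

For good $y$, the exponents in Lemma 9 are at most $C$. The product is then at most $\sum C^{\omega(de)}d^{-1/2}$, summed over coprime squarefree $d\mid cc'(c-c')$ and $e\mid(c,c')$ composed of primes $>w$.

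- If $1<de\le T^\vartheta$, these divisibilities have probability at most $C^{\omega(de)}/(de^2)$. Such terms total at most $Cw^{-1/2}$.
- The terms with $d>T^{\vartheta/2}$ total $o(1)$ by the divisor bound.
- So do those with $e>T^{\vartheta/2}$, because Lemma 12(2) and Cauchy–Schwarz give $\mathbf P(e\mid c)\le T^{o(1)}e^{-1/2}$.

This proves (4).

We now fix the scales. Given $X$, put
$$L=\log\log X,\qquad T^{1-\eta_1/2}=2^L,\qquad\varepsilon=\eta_1/20,\qquad z=\exp\big((\log X)^{1-\varepsilon}\big).$$
Note that $T\le\log X$. Fix also a large integer $J$, and a finite set $\mathcal Q$ of split primes $>w$ with $\sum_{p\in\mathcal Q}1/p\ge J+1$. The constants $C$ will not depend on $J$ or $\mathcal Q$.

*Passing to ideals.* Fix a value $c$ taken by good vectors. Let
$$\mathcal U_c=\mathcal U\times\prod_{p\mid c,\,p>w}(\mathbb Z_p+c\mathcal O_p)^\times.$$
Let $\mathcal G$ be the group of fractional ideals prime to $cW$, modulo principal ideals with a generator in $\mathcal U_c$. It has order $|c|\,T^{o(1)}$.

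Let $A_y^*\subset A_y$ consist of the elements which are units at the primes $p>w$ dividing $c$. Its relative density is $\varphi_c=\prod_{p\mid c,\,p>w}(1-1/p)$, and it is the set of integers of $K$ in a coset of $\mathcal U_c$. Since $\mathcal U$ contains no nontrivial root of unity, taking the prime-to-$cW$ part $\mathfrak a$ of $(\alpha)$ is a bijection from $A_y^*$ onto the integral ideals in a class $[y]\in\mathcal G$. This class determines $A_y$. We have $N\alpha=n_0N\mathfrak a$ with $n_0$ constant, and we write $n(\mathfrak a)=kn_0N\mathfrak a+\kappa c$.

For a function $\Phi$ on integral ideals prime to $cW$, define
$$R[\Phi](n)=b_c\sum_{n(\mathfrak a)=n}\Phi(\mathfrak a),\qquad\mathrm{Av}\,\Phi=\frac{Wb_c}{X\int\psi}\sum_{\mathfrak a}\Phi(\mathfrak a)\,\psi\Big(\frac{n(\mathfrak a)}X\Big),$$
where $b_c=k/(\nu Wd_y|\mathcal G|)=T^{o(1)}$. Thus $R[|\mathcal G|\mathbf 1_{[y]}]$ is the part of $R_y$ coming from $A_y^*$. By counting lattice points, the multiples of an ideal $\mathfrak m$ in any given class have mass
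$$\frac{\varphi_c}{|\mathcal G|\,N\mathfrak m}+O(X^{-1/2+o(1)}).\tag{5}$$

Let $\mathcal G^0$ be the image of the map $x\mapsto\bar x/x$ on $\mathcal G$, and let $I$ be its index. If $x$ is in the kernel, then $x^2=x\bar x$ is one of the $O(1)$ classes of rational integers. Since $\mathcal G$ has $O(1)+\omega(c)$ generators, $I\ll2^{\omega(c)}=T^{o(1)}$.

Partition the good vectors into *pieces* according to $c$ and the coset $[y]\mathcal G^0$. There are at most $T^{1+o(1)}$ pieces. For a piece $i$ of probability $P_i$, put
$$Z_i(\mathfrak a)=|\mathcal G|\,\mathbf P\big(y\in i,\ \mathfrak a\in[y]\big).$$
As a function on $\mathcal G$, it has mean $P_i$. Call its mean square $V_i$. Lemma 12 gives
$$V_i\le T^{-\eta_1+o(1)}P_i,\qquad\sum_iP_i^2\le T^{-1+o(1)}.\tag{6}$$

For $\rho$ as in Theorem 11, define $\Phi_i^\rho$ in the same way as $Z_i$, but weight each $y$ by $\operatorname{tr}\rho(\text{color of }v)/\dim\rho$. Here $vy\in A_y^*$ is the element corresponding to $\mathfrak a$, and the weight is zero if $v$ is imprimitive. Then $|\Phi_i^\rho|\le Z_i$.

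*Conjugating prime factors.* Let $\mathcal S$ be the set of split primes $p\le z$ not dividing $cW$. Write $\mathfrak a=\mathfrak b\mathfrak r$, where $\mathfrak b$ is the part of $\mathfrak a$ above $\mathcal S$. Call $\mathfrak a$, and also $\mathfrak b$, *rich* if $N\mathfrak b$ is squarefree and $\mathfrak b$ has

- at least $J$ prime factors above $\mathcal Q$,
- at least $(1-2\varepsilon)L$ other prime factors, and
- at most $2L$ prime factors in all.

Call a rich $\mathfrak a$ *typical* if $N\mathfrak a$ is squarefree with at most $(1+\varepsilon)L$ prime factors. For typical $\mathfrak a$, the row $v$ is primitive.

In every class, the atypical ideals have relative mass at most $C/w+2/J+o(1)$. This is Turán's variance argument, based on (5). The three counts of prime factors have means at least $2J$, $(1-\varepsilon+o(1))L$ and $(1+o(1))L$, with variances asymptotically no larger than the means. The event $p^2\mid N\mathfrak a$ has relative mass $O(p^{-2})$.

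On rich ideals, define
$$\mathsf F\Phi(\mathfrak a)=2^{-\omega(\mathfrak b)}\sum_{\mathfrak d\mid\mathfrak b}\Phi(\mathfrak a\bar{\mathfrak d}/\mathfrak d).$$
Let $\mathsf F'$ be the same average taken only over those $\mathfrak d$ with no prime above $\mathcal Q$. The substitutions preserve norms, richness and typicality. So $\mathsf F$ and $\mathsf F'$ are orthogonal projections with respect to $\mathrm{Av}$, and inserting either one does not change $R[\mathbf 1_{\rm typ}\Phi]$.

**Lemma 13.** *Let $E_i=IP_i^2+2^{-(1-3\varepsilon)L}V_i$. For large $X$,*
$$\mathrm{Av}\big[\mathbf 1_{\rm rich}(\mathsf F'Z_i)^2\big]\le2E_i,\qquad\mathrm{Av}\big[\mathbf 1_{\rm rich}|\mathsf F\Phi_i^\rho|^2\big]\le2^{1-J}E_i+(\log X)^{-100}.$$

*Proof.* Fix a rich $\mathfrak b$, so that $N\mathfrak b=X^{o(1)}$. Detect that $\mathfrak r$ has no prime above $\mathcal S$ by inclusion–exclusion over divisors $\mathfrak e\mid\mathfrak r$, truncated at $m=\lceil100L\rceil$ prime factors. The ideals $\mathfrak e$ have norm $X^{o(1)}$. By Bonferroni's inequalities, the truncation error is governed by
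$$\sum_{\omega(\mathfrak e)=m}\frac1{N\mathfrak e}\le\frac{L^m}{m!}\le(\log X)^{-300}.$$
By (5), the ideals with this $\mathfrak b$ in a given class thus have mass $(1+o(1))\varphi_c\Pi/(|\mathcal G|N\mathfrak b)$, where $\Pi=\prod_{p\in\mathcal S}(1-1/p)^2\gg1/\log X$.

The first average equals $\mathrm{Av}[\mathbf 1_{\rm rich}Z_i\,\mathsf F'Z_i]$. Expanding in characters of $\mathcal G$, it is at most
$$(1+o(1))\sum_\chi|\widehat Z_i(\chi)|^2\,m(\chi),\qquad m(\chi)=\sum_{\mathfrak b\text{ rich}}\frac\Pi{N\mathfrak b}\prod_{\substack{\mathfrak p\mid\mathfrak b\\N\mathfrak p\notin\mathcal Q}}\frac{1+\chi(\bar{\mathfrak p}/\mathfrak p)}2.$$
The $I$ characters which are trivial on $\mathcal G^0$ contribute at most $IP_i^2$.

For any other $\chi$, the function $\xi(\mathfrak a)=\chi(\bar{\mathfrak a}/\mathfrak a)$ is a nonprincipal ray class character of modulus $\ll T$. Summing over the two primes above $p$ produces the nonnegative factor $(1+\operatorname{Re}\xi(\mathfrak p))/p$. We may therefore insert the weight $2^{\omega'-(1-2\varepsilon)L}\ge1$, where $\omega'$ counts the primes not above $\mathcal Q$, and then drop the richness conditions. This gives
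$$m(\chi)\le2^{-(1-2\varepsilon)L}\exp\Big(\sum_{p\in\mathcal S\setminus\mathcal Q}\frac{2\operatorname{Re}\xi(\mathfrak p)}p\Big).$$
By Mertens' estimate, the exponential is $\ll|L_\xi(1+1/\log z)|$, where $L_\xi$ is the Hecke $L$-function. The standard upper bound for this is $\ll\log T$. Hence $m(\chi)\le2^{-(1-3\varepsilon)L}$, and Parseval gives the first estimate.

The second average equals $\mathrm{Av}[\mathbf 1_{\rm rich}\Phi_i^\rho\,\overline{\mathsf F\Phi_i^\rho}]$. The terms in which $\mathfrak d$ has no prime above $\mathcal Q$ contribute at most
$$2^{-J}\mathrm{Av}[\mathbf 1_{\rm rich}Z_i\,\mathsf F'Z_i]\le2^{1-J}E_i.$$
In the other terms, apply the truncated inclusion–exclusion. Its total error is $O((\log X)^{-200})$.

There remain $X^{o(1)}$ sums, indexed by $\mathfrak b,\mathfrak d,\mathfrak e$ and by $y,y'$ in the piece with $[y']=[y][\bar{\mathfrak d}/\mathfrak d]$. In each of them, the substitution $\mathfrak a\mapsto\mathfrak a\bar{\mathfrak d}/\mathfrak d$ is $\alpha\mapsto\tau\alpha$ for a fixed generator $\tau$ of $\bar{\mathfrak d}/\mathfrak d$. Define a rational matrix $g$ by $\tau y=gy'$, so that $\tau\cdot vy=(vg)y'$. Then
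$$\det g=N(\tau)\,c(y)/c(y')=1,$$
and the denominator of $g$ divides $cN\mathfrak d$. Some $p\in\mathcal Q$ divides $N\mathfrak d$. At this prime, $y$ and $y'$ are both bases of $\mathcal O_p$, while $\tau\in p^{-1}\mathcal O_p\setminus\mathcal O_p$. So $p$ divides the denominator exactly once.

Write the sum over $v$ as a sum over $h\in\Delta$, and split it into cosets $h_0\Delta(q)$ with $q=W'(cN(\mathfrak b\mathfrak e))^4=X^{o(1)}$. On each coset, the congruence conditions on $v$ and the primitivity of $vg$ are constant. If $h=h_0\gamma$, and $h_0'\in\Delta$ has the same first row as $h_0g$, then $h_0'g^{-1}\gamma g\in\Delta$ has first row $vg$. The product of the two color weights is therefore
$$(\dim\rho)^{-2}\operatorname{tr}\Big[\big(\rho(h_0)\otimes\bar\rho(h_0')\big)\,(\rho\otimes\bar\rho^{\,g})(\gamma)\Big].$$
By Theorem 11 and Lemma 7, each sum is $O(X^{1-\eta'})$, where $\eta'>0$ depends only on $\min_{p\in\mathcal Q}\lambda_p$. After division by $X$, their total is negligible. ∎

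Returning to (1), put
$$R^\flat=\sum_iR[\mathbf 1_{\rm typ}Z_i],\qquad R^\sharp=R^\flat+\sum_{\rho\ne1}(\dim\rho)^2\sum_iR[\mathbf 1_{\rm typ}\Phi_i^\rho].$$
By orthogonality of characters, $R^\sharp$ counts only rows of trivial color. So $R^\sharp(n)\ne0$ implies $n\in H(\Gamma u)$.

We have $0\le R^\flat\le\mathbf E[\mathbf 1_{\rm good}R_y]$ and $\langle R^\flat\rangle\ge1-C/w-2/J-o(1)$. By (2) and (4), pairs with $c\ne c'$ contribute at most $1+Cw^{-1/2}+o(1)$ to $\langle(R^\flat)^2\rangle$.

For pairs with $c=c'$, replace $Z_i$ by $\mathsf F'Z_i$. The pieces with a given $c$ have disjoint supports, and at most $2^{(1+\varepsilon)L}$ typical ideals share a norm. By Cauchy–Schwarz, Lemma 13 and (6), these pairs contribute at most
$$T^{o(1)}\,2^{(1+\varepsilon)L}\sum_iE_i\le T^{o(1)}\Big(\frac{2^{(1+\varepsilon)L}}T+\frac{2^{4\varepsilon L}}{T^{\eta_1}}\Big)=o(1).$$
Therefore
$$\langle(R^\flat-1)^2\rangle\le C(w^{-1/2}+1/J)+o(1).\tag{7}$$

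Next, $\mathsf F\Phi_i^\rho$ is supported on one coset of $\mathcal G^0$, which has mass at most $(1+o(1))/I$. Cauchy–Schwarz and Lemma 13 give
$$\langle|R^\sharp-R^\flat|\rangle\le C\,2^{-J/2}\sum_i\Big(P_i+\big(2^{-(1-3\varepsilon)L}V_i\big)^{1/2}\Big)+o(1).$$
By (6) and the bound on the number of pieces, the square roots add up to at most
$$\big(T^{1-\eta_1+o(1)}\,2^{-(1-3\varepsilon)L}\big)^{1/2}=o(1).$$
Thus $\langle|R^\sharp-R^\flat|\rangle\le C2^{-J/2}+o(1)$.

If $R^\sharp(n)=0$, then $|R^\flat(n)-1|$ or $|R^\sharp(n)-R^\flat(n)|$ is at least $\frac12$. Combining the last bound with (7) and letting $J\to\infty$, we obtain (1). This proves case (II), granted Theorem 11.

&nbsp;

**§ Hecke Translates of Noncongruence Representations**

That noncongruence data are independent of their Hecke translates is a theme of Ihara's lemma, of Serre's letter in [Tho], and of [Ber, CDT]. We need a version which is uniform in the translate and survives all congruence covers. It rests on three lemmas.

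**Lemma 14.** *Let $\sigma$ be a representation of a congruence subgroup, with finite image. If no congruence subgroup fixes a nonzero vector, then $\lambda(\sigma)>0$.*

*Proof.* A function which is equivariant under $\Delta(q)$ has mean zero on $(\ker\sigma\cap\Delta(q))\backslash\mathbb H^2$, since its mean is a fixed vector. By Bourgain–Varjú [BV], the reductions of $\ker\sigma$ modulo all $q$ form a family of expanders. By the comparison of combinatorial and geometric gaps [BGS], the first eigenvalues of these surfaces are bounded away from zero. ∎

The representation $\rho$ stays irreducible and nontrivial on every congruence subgroup of $\Delta$. So the lemma applies to $\rho$, which proves the first claim of Theorem 11. It also applies to the traceless part of $\rho\otimes\bar\rho$.

**Lemma 15.** *Suppose that $\lambda(\sigma_1\otimes\bar\rho)<\epsilon$ and $\lambda(\sigma_2\otimes\bar\rho)<\epsilon$, with $\epsilon$ small in terms of $\rho$. Then $\lambda(\sigma_1\otimes\bar\sigma_2)\le C_\rho\,\epsilon$.*

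*Proof.* Work on a common congruence cover, with its probability measure and with Hilbert–Schmidt norms. Take equivariant functions $f_i:\mathbb H^2\to\mathrm{Hom}(V_\rho,V_{\sigma_i})$ of mean square $1$ and energy less than $\epsilon$. In this proof, implied constants depend only on $\rho$.

By Selberg's bound, $|f_i|$ is within $O(\sqrt\epsilon)$ of $1$ in $L^2$. We may therefore truncate $f_i$ radially so that $|f_i|\le2$. This moves it by $O(\sqrt\epsilon)$ and does not increase its energy.

Now $f_i^*f_i$ has energy $O(\epsilon)$. By Lemma 14, its traceless part has norm $O(\sqrt\epsilon)$. So $f_i^*f_i$ is within $O(\sqrt\epsilon)$ of the scalar $1/\dim\rho$. The function $f_1f_2^*$ is equivariant for $\sigma_1\otimes\bar\sigma_2$ and has energy $O(\epsilon)$. Its mean square is
$$\int\operatorname{tr}(f_1^*f_1f_2^*f_2)=\frac1{\dim\rho}+O(\sqrt\epsilon).\qquad∎$$

Let $\Lambda$ be the principal congruence subgroup of level $M$ in $\mathrm{SL}_2(\mathbb Z[1/p])$.

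**Lemma 16.** *If $g\in\Lambda\setminus\Delta$, then $\rho^g$ and $\rho$ are not isomorphic on any congruence subgroup.*

We use two classical theorems.

- Every subgroup of finite index in $\mathrm{SL}_2(\mathbb Z[1/p])$ is a congruence subgroup (Mennicke; see [Ser]).
- Let $\mathbb A_f$ be the finite adeles of $\mathbb Q$. A topological central extension of $\mathrm{SL}_2(\mathbb A_f)$ by a finite cyclic group is trivial if it splits over $\mathrm{SL}_2(\mathbb Q)$ (Moore [Moo]; see also [PR]).

The way we combine them follows an idea of Deligne [Del].

*Proof.* The elements $g\in\Lambda$ for which such an isomorphism exists form a group containing $\Delta$. Since $\mathrm{SL}_2(\mathbb Z_p)$ is a maximal subgroup of $\mathrm{SL}_2(\mathbb Q_p)$, strong approximation shows that $\Delta$ is maximal in $\Lambda$. So suppose that the group is all of $\Lambda$.

The intertwiners are unique up to scalars, and they normalize the finite irreducible group $\rho(\Delta)$. They thus extend $\rho$ to a projective representation of $\Lambda$ with finite image. By the congruence subgroup property, $\rho$ is scalar on a congruence subgroup. Hence $\rho$ is a character, with values in a finite cyclic group $\mu$.

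By a *germ* we mean a homomorphism from a congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$ to $\mu$, two being identified if they agree on a smaller one. Then $\rho$ is a nontrivial germ fixed by $\Lambda$.

Let $\chi$ be a germ fixed by $\Lambda_1=\mathrm{SL}_2(\mathbb Q)\cap\Omega$, where $\Omega<\mathrm{SL}_2(\mathbb A_f)$ is open and contains $\mathrm{SL}_2(\mathbb Q_p)$. The graphs of $\chi$ on small congruence subgroups form a neighborhood basis for a group topology on $\Lambda_1\times\mu$. The completion is a central extension $\mathcal E(\chi)$ of $\Omega$ by $\mu$, and products of germs correspond to Baer sums. This extension splits abstractly over $\Lambda_1$, and continuously over a compact open subgroup.

We claim that $\chi$ is trivial if $\mathcal E(\chi)$ splits over $\mathrm{SL}_2(\mathbb Q_p)$. That group is perfect, so its lift commutes with the lift of a small compact open subgroup $\Omega^p$ away from $p$. Hence $\mathcal E(\chi)$ splits over $\mathrm{SL}_2(\mathbb Q_p)\times\Omega^p$. The resulting continuous retraction to $\mu$ restricts to a character of a congruence subgroup of $\mathrm{SL}_2(\mathbb Z[1/p])$, whose germ is $\chi^{-1}$. This germ is trivial by the congruence subgroup property, which proves the claim.

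Now take any $g\in\mathrm{SL}_2(\mathbb Q)$. Over $\mathrm{SL}_2(\mathbb Q_p)$, the extension $\mathcal E(\rho^g)$ is the pullback of $\mathcal E(\rho)$ by an inner automorphism, and so is isomorphic to it. The claim, applied to $\rho^g/\rho$, shows that $\rho^g=\rho$ as germs.

So $\rho$ is fixed by all of $\mathrm{SL}_2(\mathbb Q)$, and we may take $\Omega=\mathrm{SL}_2(\mathbb A_f)$. By Moore's theorem $\mathcal E(\rho)$ splits. The claim then makes $\rho$ trivial, a contradiction. ∎

Returning to Theorem 11, suppose that $\lambda(\rho\otimes\bar\rho^{\,g})<\epsilon$ with $\epsilon$ small. For $h\in\Delta$ we have $\rho^h\cong\rho$, so also $\lambda(\rho\otimes\bar\rho^{\,hg})<\epsilon$. Apply Lemma 15 to $\rho^g$ and $\rho^{hg}$, and conjugate by $g^{-1}$. This gives
$$\lambda(\rho\otimes\bar\rho^{\,g'})\le C_\rho\,\epsilon,\qquad g'=g^{-1}hg.$$

By strong approximation, choose $h$ very close to $1$ at all primes other than $p$ which divide $M$ or the denominator of $g$. At $p$, choose it so that $g'$ is not integral. Then $g'\in\Lambda\setminus\Delta$, and its denominator divides $p^2$.

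Such matrices fill finitely many double cosets $\Delta g'\Delta$. On each of them $\lambda(\rho\otimes\bar\rho^{\,g'})$ is constant, and it is positive by Lemmas 14 and 16. So $\epsilon$ is bounded below in terms of $\rho$ and $p$ alone. This proves Theorem 11, and with it Theorems 5 and 3.

&nbsp;

**§ The Remaining Case**

Our bound for the exceptional set is only $o(X)$, whereas [BK, FSZ] save a power under their hypotheses. Theorem 3 also leaves one kind of orbit untreated: that of a circle which touches no other, when $\Gamma$ has no cusp of rank two. There the stabilizer of a circle leads to the condition that a quadratic polynomial in $n$ be a norm from $K$. We do not know the analogue of Lemma 8 for two such conditions.

**Question 17.** Does the asymptotic local-global principle hold for these orbits as well?

&nbsp;
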